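\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\newcommand{\X}{\mathbb X}
\newcommand{\D}{\mathcal D}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Sharp decay exponents]{Sharp decay exponents for trilinear oscillatory integrals: all analytic phases and all Lebesgue exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal decay exponent of trilinear oscillatory integrals of convolution type in the plane, for every real analytic phase and every triple of Lebesgue exponents. It is the integrability threshold of an explicit weight. This extends Xiao's $L^2$ theorem and, apart from the endpoint, answers for these forms a question of Christ, Li, Tao and Thiele. The main tool is a uniform $L^3$ estimate on rectangles of arbitrary eccentricity.
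\end{abstract}

\maketitle

\section{Introduction}

This paper determines the rate of decay, on $L^{p_1}\times L^{p_2}\times L^{p_3}$, of the form
\[
\Lambda_S(f_1,f_2,f_3)=\iint e^{i\lambda S(x,y)}f_1(x)f_2(y)f_3(x+y)a(x,y)\,dxdy .
\]
Here $S$ is real analytic and $a$ is a smooth cut-off with small support near $0$. We put $x_1=x$, $x_2=y$, $x_3=-x-y$, and regard $f_3$ as a function of $x_3$. Let
\[
D=\partial_x\partial_y(\partial_x-\partial_y),\qquad P=DS .
\]
If $P\equiv0$, the phase can be absorbed into the $f_j$. We therefore assume $P\not\equiv0$.

\subsection{Background}

Christ, Li, Tao and Thiele \cite{CLTT} proved power decay for polynomial phases. Li \cite{Li} obtained the sharp $L^2$ rate $|\lambda|^{-1/6}$ when $P(0)\neq0$. Xiao settled the degenerate case in $L^2$. Let $n-3$ be the order of vanishing of $P$ at $0$.

\begin{theorem}[Xiao \cite{X}]\label{xiao}
One has $|\Lambda_S|\le C|\lambda|^{-\frac1{2n}}\prod\|f_j\|_2$, and the exponent is sharp if $a(0)\ne0$.
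\end{theorem}

Deng, Shi and Yan \cite{DSY} extended this to smooth phases. Gressman and Xiao \cite{GX} studied other exponents. They obtained the rate $|\lambda|^{-1/4}$ when $P(0)\neq0$. For bounded functions and general $S$ they obtained, up to logarithms, the exponent $1/\max\{4,\kappa+2,n/2\}$, where $\kappa$ is read off from Newton polygons of $P$. This exponent is sharp when $n\ge9$ and $\kappa\le n/2-2$.

\subsection{Motivation}

The optimal exponent was asked for in \cite{CLTT}. Finding it for general $(p_1,p_2,p_3)$ is posed as a problem in both \cite{X} and \cite{GX}. Gressman and Xiao identify two obstacles. The first is to pass the exponent $1/4$. The second is that the answer for degenerate phases remained unclear even if one granted the rate $|\lambda|^{-1/3}$ on $L^3\times L^3\times L^3$ for $P(0)\ne0$. We deal with both.

\subsection{Results}

Write $\alpha_j=1/p_j$ and $\alpha=\alpha_1+\alpha_2+\alpha_3$. We assume
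\begin{equation}\label{range}
0\le\alpha_j<1,\qquad \alpha<2 .
\end{equation}
For the other triples in $[1,\infty]^3$ there is no power decay when $a(0)\ne0$; see \eqref{test}. For $0\le\delta<1/3$ set $\theta_j=(\alpha-\alpha_j+\delta-1)_+$ and
\[
W_\delta=|P|^{-\delta}\prod_{j=1}^3|x_j|^{\delta-\alpha_j}\Big(\frac{|x|+|y|}{|x_j|}\Big)^{\theta_j}.
\]
The weight $W_0$ is integrable near $0$. Define
\[
\delta_S(\mathbf p)=\sup\big\{\delta\in[0,\tfrac13):\ W_\delta\in L^{1/(1-3\delta)}\text{ near }0\big\}.
\]

\begin{theorem}\label{main}
Let $S$ be real analytic with $P\not\equiv0$. There is a neighborhood $\mathcal V$ of $0$, depending only on $S$, such that for $a\in C_c^\infty(\mathcal V)$, all exponents in \eqref{range} and all $\epsilon>0$,
\[
|\Lambda_S(f_1,f_2,f_3)|\le C_\epsilon|\lambda|^{-\delta_S(\mathbf p)+\epsilon}\prod_{j=1}^3\|f_j\|_{p_j},\qquad|\lambda|\ge1 .
\]
If $a(0)\neq0$, no estimate with a decay exponent larger than $\delta_S(\mathbf p)$ holds.
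\end{theorem}

For $p_1=p_2=p_3=2$ the threshold is the exponent $1/(2n)$ of Theorem \ref{xiao}. If $P(0)\neq0$, it is $\min\{\frac13,\frac{2-\alpha}3,\frac{1-\max\alpha_j}2\}$. For bounded functions,
\[
\frac1{\delta_S(\infty,\infty,\infty)}=3+\frac1{c_S},\qquad
c_S=\sup\Big\{c\ge0:\ \Big|\frac{xy(x+y)}{P}\Big|^{c}\in L^1\text{ near }0\Big\}.
\]
The following examples, all for bounded functions, compare this with \cite{GX}.
\[
\begin{array}{c|c|c}
P&\text{exponent in \cite{GX}}&\text{optimal exponent}\\ \hline
y&1/4&1/3\\
(x^2+y^2)^2&1/4&2/7\\
(y-x)^2+x^{2k},\ k\ge2&1/5&(k+1)/(5k)
\end{array}
\]
The last row shows that the exponent is not determined by the Newton polygons of $P$ in the coordinates $(x_i,x_j)$.

\subsection{Methods}

As in Phong--Stein \cite{PS} and in \cite{X}, we cut a neighborhood of $0$ into rectangles on which $|P|$ is essentially constant. These rectangles can be very thin. We need the following van der Corput lemma, uniform in their shape.

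\begin{theorem}\label{local}
Let $Q$ be an axis-parallel rectangle with horizontal side $\ell$ and vertical side $w\le\ell$. Let $\phi$ be real and smooth, and suppose that on $5Q$
\[
|D\phi|\gtrsim\mu,\qquad|\partial_x^i\partial_y^jD\phi|\lesssim_{i,j}\mu\,\ell^{-i}w^{-j}\quad(i,j\ge0).
\]
Then
\[
\Big|\iint_Qe^{i\phi}\prod_jf_j(x_j)\,dxdy\Big|\lesssim_\epsilon(1+\mu\ell^3)^\epsilon\mu^{-1/3}\prod_j\|f_j\|_3 .
\]
\end{theorem}

Two deep results are quoted in its proof. One is refined decoupling \cite{GIOW}. The other is the Furstenberg set theorem of Ren and Wang \cite{RW}, in the curvilinear form of Orponen, Py\"or\"al\"a and Yi \cite{OPY}.

Combining these two kinds of estimates is an idea of Wang and Wu \cite{WW}; see also \cite{Wu}. Our use of decoupling is close to that in \cite{CIW}. Counting incidences at three independent scales follows \cite{CPZ}. The choice of scales from a Lipschitz profile is in the spirit of \cite{KS}, and the bootstrap in Lemma \ref{inc} is modeled on \cite{OSW}. Limiting entropies of wave packets are also used in \cite{F}.

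\subsection*{Concluding remarks}

We do not decide when the factor $|\lambda|^\epsilon$ can be removed. In that respect Theorem \ref{xiao} and the sharp cases of \cite{GX} remain more precise where they apply.

Section \ref{prelim} reduces Theorem \ref{local} to Proposition \ref{pair}, a statement about two functions. Section \ref{chains} turns that statement into entropy inequalities, and Section \ref{ppair} proves it. Theorem \ref{main} is proved in Section \ref{pmain}.

\section{Preliminary}\label{prelim}

\begin{lemma}\label{normal}
Let $Q=[0,\ell]\times[0,w]$ with $w\le\ell$, and let $\phi$ be smooth on $5Q$. After subtracting a sum $\sum\phi_j(x_j)$ from $\phi$, one has on $Q$
\begin{equation}\label{nf}
\phi(x,0)=\phi(0,y)=0,\qquad\phi_{xy}(x,y)=-\int_0^yD\phi(x+t,y-t)\,dt .
\end{equation}
In particular $|\phi|\le\ell w^2\sup_{5Q}|D\phi|$ on $Q$.
\end{lemma}

\begin{proof}
Subtract $g(x+y)$ with $g''=\phi_{xy}(\cdot,0)$, and then functions of $x$ and of $y$. Finally use $\frac d{dt}\phi_{xy}(x+t,y-t)=D\phi(x+t,y-t)$.
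\end{proof}

Let $1\le R_1,R_2\le R$, and let $\Phi$ be real and smooth on $\R^2$, with
\begin{equation}\label{Phi}
|\Phi_{xy}|\gtrsim1,\qquad|\partial_x^i\partial_y^j\Phi_{xy}|\lesssim_{i,j}R_1^{-i}R_2^{-j}.
\end{equation}
Let $E$ be a finite set of quadruples $\gamma=(x,y,\xi,\eta)$ with
\[
(x,y)\in\Z^2\cap([0,R_1]\times[0,R_2]),\qquad\xi-\eta=\Phi(x,y),
\]
such that the values of $\xi$ over each $(x,y)$ are $1$-separated. Define phases by
\[
(\phi_1^\gamma)'(u)=\eta+\Phi(u,y),\qquad(\phi_2^\gamma)'(v)=\xi-\Phi(x,v).
\]

\begin{proposition}\label{pair}
Let $|f_j|\le1$ and $A_j\ge R^{-C_0}$ for $j=1,2$. Suppose that for each $\gamma\in E$
\[
\Big|\int_{I_j}f_j\psi_je^{i\phi_j^\gamma}\Big|\ge A_j,\qquad j=1,2,
\]
for some unit intervals $I_1\subset[x-2,x+2]$ and $I_2\subset[y-2,y+2]$ with integer endpoints, and some $\psi_j$ in a fixed bounded subset of $C_b^\infty(\R)$. Put $G_j=A_j^3|E|/\|f_j\|_2^2$. Then
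\[
\min\{G_1G_2^2,\ G_1^2G_2\}\lesssim_\epsilon R^\epsilon .
\]
\end{proposition}

The hypotheses are symmetric in the two functions, with $\Phi(x,y)$ replaced by $-\Phi(y,x)$.

\subsection{Proof of Theorem \ref{local}, assuming Proposition \ref{pair}}

Translate and dilate so that $Q=[0,\ell]\times[0,w]$ and $\mu=1$. Use a cut-off to make $D\phi$ a nonzero constant outside $5Q$, without changing it on $3Q$. Define $\phi$ on $\R^2$ by \eqref{nf}. The hypotheses now hold everywhere.

Let $R=2+3\ell$, and let each $f_j$ be supported in the corresponding projection of $Q$. If $\|f_j\|_3=1$, the part of $f_j$ where $|f_j|\notin[R^{-10},R^{10}]$ has $L^2$ norm $O(R^{-5})$. Such parts are harmless by Young's inequality. After splitting into $O(\log R)$ level sets and renormalizing, we may assume
\[
|f_j|\le1,\qquad\|f_j\|_3^3\sim\|f_j\|_2^2\gtrsim R^{-30}.
\]

\emph{Case 1: $w\ge1$.} Let $D_1=\partial_y$, $D_2=-\partial_x$ and $D_3=\partial_x-\partial_y$, with indices modulo $3$. Then $D_jx_j=0$, $D_jx_{j+1}=1$ and $D_jx_{j+2}=-1$. The functions $s_j=-D_{j+1}D_{j+2}\phi$ satisfy $D_js_j=D\phi$.

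For a lattice point $\mathbf x\in Q$, choose $\xi_j^0$ with $d\phi(\mathbf x)=\sum\xi_j^0dx_j$. Let $\varphi_j(x_j)$ have first derivative $\xi_j^0$ at $\mathbf x$, and second derivative $s_j$ on the line through $\mathbf x$ where $x_{j+1}$ is constant. The remainder $r=\phi-\sum\varphi_j$ has zero gradient at $\mathbf x$. Moreover $-D_{j+1}D_{j+2}r=s_j-\varphi_j''$ is, near $\mathbf x$, an integral of $D\phi$ over a bounded segment. Hence $e^{ir}$ is bounded in $C^\infty$ near the unit square at $\mathbf x$.

Expand $e^{ir}$, times a cut-off, in a Fourier series. The coefficients decay rapidly and uniformly in $\mathbf x$, and each mode can be absorbed into $f_1$ and $f_2$. Then expand the third function in a Fourier series of period $2\pi$. It remains to bound
\[
\sum_{\mathbf x}\sum_{\zeta\in\Z}a_1a_2a_3,\qquad
a_j(\mathbf x,\zeta)=\Big|\int_{J_j}f_j(t)e^{i\varphi_j(t)+i\zeta t}dt\Big|,
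\]
where the $J_j$ are the projections of the unit square at $\mathbf x$. By Bessel's inequality, the terms with some $a_j\le R^{-C_0}$ contribute $O(R^{2-C_0})$. So we may restrict to the set $E$ where $a_j\sim A_j\ge R^{-C_0}$ for all $j$. With $G_j=A_j^3|E|/\|f_j\|_2^2$, we must show that $G_1G_2G_3\lesssim R^\epsilon$.

For the pair $(f_j,f_{j+1})$, take $\Phi=D_{j+2}\phi$ in the coordinates $(x_j,x_{j+1})$, with $\xi=\xi_j^0+\zeta$ and $\eta=\xi_{j+1}^0+\zeta$. The mixed derivative of $\Phi$ is $D\phi$. The phases $\phi_1^\gamma,\phi_2^\gamma$ have second derivatives $s_j,s_{j+1}$ along coordinate lines through $\mathbf x$. Thus their exponentials differ from those in $a_j,a_{j+1}$ by factors bounded in $C^\infty$.

After an integer translation, Proposition \ref{pair} applies to the pairs $(1,2)$ and $(2,3)$. For the pair $(3,1)$, split $E$ into sets $E_I$ on which $x_1$ lies in an interval $I$ of length $w$. The corresponding restrictions $f_{1,I},f_{3,I}$ have bounded overlap. So some $I$ satisfies $\|f_{j,I}\|_2^2/\|f_j\|_2^2\lesssim|E_I|/|E|$ for both $j=1,3$. Apply the proposition to $E_I$ with $R_1,R_2\sim w$.

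Thus each pair can be ordered as $(i,j)$ so that $G_iG_j^2\lesssim R^\epsilon$. If the three ordered pairs form a cycle, their product bounds $(G_1G_2G_3)^3$. Otherwise two of them have the same first index, and their product bounds $(G_1G_2G_3)^2$.

\emph{Case 2: $w<1$.} H\"older's inequality bounds the norm of the form by $C(\ell w^2)^{1/3}$, so we may assume that $R_1=\ell w^2$ is large. Let $\tilde\phi(x,y)=\phi(w^{-2}x,wy)$. For $|y|\le2w$ we have $\phi_{xyy}=\phi_{xxy}-D\phi$ and $\phi_{xxy}=O(w/\ell)$. Hence $\Phi=-\tilde\phi_y$ satisfies \eqref{Phi} for $|y|\le2$, with $R_2=1$. Modify it for $|y|\ge1$ so that \eqref{Phi} holds everywhere.

By \eqref{nf}, $\tilde\phi(x,y)-\tilde\phi(m,y)$ is bounded in $C^\infty$ near $[m,m+1]\times[0,1]$. Remove it by a Fourier series. On each $x$-interval of length $w^{-2}$ use
\[
\Big|\iint F_1(x)F_2(y)F_3(x+y)\Big|\le\|F_1\|_2\|\widehat F_2\|_\infty\|F_3\|_2 .
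\]
By H\"older's inequality, the form is $\lesssim w^{1/3}\|f_1\|_3\|f_3\|_3\|b\|_{\ell^3}$, where
\[
b_m=\sup_\xi\Big|\int_0^1g(y)e^{i\tilde\phi(m,y)+i\xi y}dy\Big|\quad(0\le m\le R_1),\qquad g(y)=f_2(wy).
\]
It suffices to show that $\|b\|_{\ell^3}^3\lesssim R^\epsilon\|g\|_2^2$.

Fix a dyadic $A_2\ge R^{-C_0}$. For each $m$ with $b_m\sim A_2$, put into $E$ one quadruple $\gamma$ over $(m,0)$ whose $\xi$ nearly attains the supremum. Apply Proposition \ref{pair} with $g$ as the second function. As the first function take $e^{-i\phi_1^\gamma}$ on each of these intervals $[m,m+1]$, and zero elsewhere. Then $A_1=G_1=1$, so $G_2\lesssim R^\epsilon$. Summing over $A_2$ finishes the proof. \qed

\subsection{Two quoted theorems}

Let $\mathcal EF(\omega,s)=\int F(t)e^{i(\omega t+st^2)}dt$. The next statement is \cite[Theorem 4.2]{GIOW} at scale $N^2$, summed over balls of radius $N^2$; see also \cite{DGW}.

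\begin{theorem}[Refined decoupling]\label{dec}
Fix $\chi\in C_c^\infty(\R)$ and $\ve>0$. Let $\W$ be a finite subset of $\{0,\dots,N-1\}\times\Z$, and let
\[
F(t)=\sum_{(m,b)\in\W}c_{m,b}N\chi(Nt-m)e^{-iNbt},\qquad|c_{m,b}|\sim\beta .
\]
Suppose each point of $Y\subset\{|s|\lesssim N^2\}$ lies in at most $\nu\ge1$ of the tubes $|\omega+2sm/N-Nb|\le\frac12N^{1+\ve}$, $(m,b)\in\W$. Then $\int_Y|\mathcal EF|^6\lesssim_\ve N^{3+\ve}\nu^2\beta^6|\W|$.
\end{theorem}

Write $|\cdot|_\varrho$ for the $\varrho$-covering number. A set $\mathcal A$ is a $(\varrho,s,C)$-set if $|\mathcal A\cap B_r|_\varrho\le Cr^s|\mathcal A|_\varrho$ for all balls of radius $r\in[\varrho,1]$. A family $\mathcal F\subset C^2[-2,2]$ is transversal with constant $C_1$ if $|g-\tilde g|+|g'-\tilde g'|\ge C_1^{-1}\|g-\tilde g\|_{C^2}$ everywhere, for all $g,\tilde g\in\mathcal F$.

\begin{theorem}[{\cite[Theorem 1.11]{OPY}}]\label{fur}
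Given $\sigma\in(0,1]$, $d\in[0,2]$ and $C_1,\epsilon>0$, there is $\epsilon'>0$ such that the following holds for all small dyadic $\varrho$. Let $\mathcal F$ be a nonempty $(\varrho,d,\varrho^{-\epsilon'})$-set in the unit ball of $C^2[-2,2]$, transversal with constant $C_1$. For each $g\in\mathcal F$ take a $(\varrho,\sigma,\varrho^{-\epsilon'})$-set of at least $M\ge1$ dyadic $\varrho$-squares in $[-1,1]^2$ meeting the graph of $g$. Then the total number of distinct squares is at least $M\varrho^{\epsilon-\min\{d,(d+\sigma)/2,1\}}$.
\end{theorem}

\section{Chains of wave packets}\label{chains}

Suppose that Proposition \ref{pair} fails. Then there is a sequence of data, with $R\to\infty$, for which both products exceed a fixed positive power of $R$. In this section and the next, $n$, $p$ and $q$ are scale parameters.

Given an integer $n$ and $\ve>0$, enlarge $R$ by a factor $O_n(1)$ so that $R=N^{2n}>\max(R_1,R_2)$ with $N$ an integer. The notation $X\lessapprox Y$ means $X\le N^{C\ve}Y$, with $C$ absolute, once $R$ is large in terms of $n$ and $\ve$. We let $n\to\infty$ and $\ve\to0$ so slowly that all such statements hold along the sequence. An error is negligible if it is $O(R^{-C})$ for every $C$.

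\subsection{Part I: A single step}

A \emph{node} of level $l\in\{0,\dots,n\}$ is a triple $T=(\theta,y,\eta)$. Here $\theta\subset[-2,R+2]$ is an interval of the grid $N^{-l}\Z$, $y\in N^{2l}\Z\cap[0,R)$ and $\eta\in N^l\Z$. Put
\[
\phi_T(u)=\eta u+\int_0^u\Phi(t,y)\,dt,\qquad c(T)=\int_\theta f_1e^{i\phi_T}.
\]
Parseval's identity gives
\begin{equation}\label{pars}
\sum_\eta|c(\theta,y,\eta)|^2=2\pi|\theta|\int_\theta|f_1|^2 .
\end{equation}

A node $T'=(\theta',y',\eta')$ of level $l+1$ is a \emph{successor} of $T$ if $\theta'\subset\theta$ and $0\le y-y'<N^{2l+2}$. It is a \emph{neighbor} of $T$ if, in addition, $|\phi_T'-\phi_{T'}'|\le N^{l+1+\ve}$ at the left endpoint $u'$ of $\theta'$.

Let $\chi_{\theta'}$ be a fixed bump, rescaled to equal $1$ on $\theta'$ and to vanish outside $3\theta'$. Let $\Psi_{T'}=(2\pi|\theta'|)^{-1}\chi_{\theta'}e^{-i\phi_{T'}}$. Fourier series give $f_1\mathbf 1_{\theta'}=\sum_{\eta'}c(T')\Psi_{T'}$. Summing over successors,
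\[
c(T)=\sum_{T'}\mathcal K(T,T')c(T'),\qquad\mathcal K(T,T')=\int\Psi_{T'}e^{i\phi_T}.
\]
The derivatives of $\phi_T-\phi_{T'}$ of order at least two are $O(|\theta'|^{-2})$. So $\mathcal K$ is bounded and decays rapidly in $|\theta'||\phi_T'(u')-\phi_{T'}'(u')|$. In particular $\sum_{T'}|\mathcal K|\lesssim N$, and the contribution of non-neighbors is negligible.

Let $c_\W(T)$ be the sum above restricted to $T'\in\W$. A \emph{window} is a set of $N$ nodes of level $l$ with the same $\theta$ and $y$ and with consecutive values of $\eta$.

\begin{lemma}\label{three}
Let $l\ge2$, and let $\W$ be a set of nodes of level $l+1$ with $\beta\le|c(T')|<2\beta$. Let $\X$ be a nonempty set of nodes of level $l$, each having at most $\nu$ neighbors in $\W$ and satisfying $|c_\W(T)|\ge A$. Assume $A,\beta\ge R^{-O(1)}$. Then $\nu\ge1$, and for every window $\mathbb O$,
\[
A\lesssim\nu\beta,\qquad|\X\cap\mathbb O|A^2\lesssim N\nu\beta^2,\qquad|\X|A^6\lessapprox N^3\nu^2\beta^6|\W| .
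\]
\end{lemma}

\begin{proof}
The bounds $\nu\ge1$ and $A\lesssim\nu\beta$ follow from the triangle inequality.

A neighbor of a node of $\X\cap\mathbb O$ is a neighbor of its first or its last node. So there are at most $2\nu$ such neighbors in $\W$. The sum $F=\sum c(T')\Psi_{T'}$ over them is supported in $3\theta$ and has $\|F\|_2^2\lesssim\nu\beta^2N^{l+1}$. Bessel's inequality for the numbers $\int Fe^{i\phi_T}$ gives the second estimate.

For the third, fix $\theta=[u_0,u_0+N^{-l}]$ and $y'$. Put $u=u_0+N^{-l}t$ and $\eta'=N^{l+1}b$. Up to constants depending on $T$ alone or on $T'$ alone,
\[
\phi_T-\phi_{T'}=\omega_Tt+s_Tt^2+\rho_T(t)-Nbt,
\]
where
\[
\omega_T=\frac{\eta+\Phi(u_0,y)-\Phi(u_0,y')}{N^l},\qquad s_T=\frac{\Phi_x(u_0,y)-\Phi_x(u_0,y')}{2N^{2l}} .
\]
The remainder $\rho_T$ is bounded in $C^\infty$, since $N^{2l+2}N^{-3l}\le1$. The points $z_T=(\omega_T,s_T)$ are $\gtrsim1$-separated, and $|s_T|\lesssim N^2$.

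Form $F$ as in Theorem \ref{dec} from the corresponding nodes of $\W$. Since $\mathcal EF$ has bounded spectrum, $c_\W(T)$ is the integral of $\mathcal EF$ against a uniformly Schwartz function centered at $z_T$. Hence
\[
A^6\lesssim\int_{|z-z_T|\le N}|\mathcal EF(z)|^6(1+|z-z_T|)^{-3}dz .
\]
A tube meeting this disc comes from a neighbor of $T$. Sum over $T$, apply Theorem \ref{dec}, and then sum over $\theta$ and $y'$.
\end{proof}

\begin{lemma}\label{step}
Let $l<n$ and $A\ge R^{-O(1)}$. The nodes of level $l$ with $|c(T)|\ge A$ can be split into $\lessapprox1$ classes. Each class has numbers $\beta\ge AN^{-2}$, $1\le m\lessapprox N$ and $1\lessapprox\Upsilon\le N$. Each $T$ in the class has a set $\mathcal P(T)$ of exactly $m$ neighbors with $|c(T')|\ge\beta$. Moreover:
\begin{enumerate}
\item[(a)] $A^2\Upsilon\lessapprox Nm\beta^2$, with an extra factor $N^4$ on the right if $l\le1$;
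\item[(b)] $N\lessapprox m\Upsilon$;
\item[(c)] each window contains $\lessapprox\Upsilon$ nodes of the class;
\item[(d)] each $T'$ lies in $\mathcal P(T)$ for $\lessapprox\Upsilon^3$ nodes $T$ of the class.
\end{enumerate}
\end{lemma}

\begin{proof}
Properties (b), (c) and (d) are trivial when $\Upsilon=N$. Successors with $|c(T')|<AN^{-2}$ contribute $O(A/N)$ to $c(T)$, so we discard them. For $l\le1$ take $m=1$, $\beta=AN^{-2}$ and $\Upsilon=N$.

For $l\ge2$, sort the remaining nodes of level $l+1$ into $O(\log R)$ sets $\W$ with $\beta\le|c(T')|<2\beta$. By \eqref{pars}, $|\W|\le R^{O(1)}$. Assign each $T$ to a set $\W$ with $|c_\W(T)|\gtrapprox A$. This gives triples $(\X,\W,\nu)$ as in Lemma \ref{three}, with $\nu\sim N^{1+\ve}$. We process each triple as follows.

Call $T'\in\W$ heavy if it is a neighbor of more than $N^\ve\nu|\X|/|\W|$ nodes of $\X$, and light otherwise. At most $N^{-\ve}|\W|$ nodes are heavy. Let $m=\lceil N^{-\ve}\nu\rceil$. The nodes of $\X$ with at least $m$ light neighbors form a class, and $\mathcal P(T)$ consists of $m$ of these neighbors. Lemma \ref{three} gives (a)--(d) with $\Upsilon=\min\{N,Nm\beta^2/A^2\}$.

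For every other $T\in\X$, either the light or the heavy nodes contribute at least half of $|c_\W(T)|$. We pass $T$ to a new triple, with $(\W_{\rm light},N^{-\ve}\nu)$ or $(\W_{\rm heavy},\nu)$ accordingly. Each passage divides $\nu$ or $|\W|$ by at least $N^\ve$. So the process stops after $O(n/\ve)$ generations, and it loses only factors $O_{n,\ve}(1)$.
\end{proof}

\subsection{Part II: Iterations}

Expanding $\psi_1e^{i(\eta-\lfloor\eta\rfloor)u}$ in a Fourier series, we attach to each $\gamma\in E$ a node $T_0=(I_1,y,\eta_0)$ with $|\eta_0-\eta|\le N^\ve$ and $|c(T_0)|\gtrsim A_1$.

Choose $\gamma\in E$ uniformly at random. Apply Lemma \ref{step}, and choose $T_1\in\mathcal P(T_0)$ uniformly. Repeat with $\beta$ in place of $A$ until $T_n$ is reached. Build a chain for $f_2$ in the same way, independently given $\gamma$.

There are $R^{o(1)}$ possible sequences of classes for the two chains. Fix the most likely one, and let $\Omega_0$ be the set of outcomes that realize it. Denote its parameters by $m_l,\Upsilon_l,\beta_l$ for $f_1$, and with primes for $f_2$. Then
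\begin{equation}\label{size}
|\Omega_0|\ge R^{-o(1)}|E|\prod_lm_lm_l' .
\end{equation}
Also $|\Omega_0|\le R^{O(1)}$, by \eqref{pars}.

\emph{Boxes.} Let $u$ and $v$ be the left endpoints of the last intervals of the two chains. Put
\[
\xi^*=(\phi_1^\gamma)'(u),\qquad\eta^*=\xi^*-\Phi(u,v)=(\phi_2^\gamma)'(v)+O(1).
\]
Summing the neighbor condition along the chain gives
\begin{equation}\label{drift}
|\phi_{T_l}'(u)-\xi^*|\lesssim N^{l+\ve}.
\end{equation}
For $p,q\in[-\frac12,1]$ and $\max(0,p+q)\le k\le2$, let $u_p=R^p\lfloor R^{-p}u\rfloor$ and $v_q=R^q\lfloor R^{-q}v\rfloor$. Define the random variables
\[
B(p,q,k)=\big(u_p,\,v_q,\,\lfloor R^{-k}(\xi^*-\Phi(u,v_q))\rfloor\big),\qquad B(p,q)=B(p,q,p+q).
\]
We say that $X$ \emph{determines} $Y$ if $Y$ takes $\lessapprox1$ values on each fiber of $X$. We write $X\simeq Y$ if each determines the other.

Up to bounded coverings, the fibers of $B(p,q,k)$ are the sets
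\begin{equation}\label{close}
|u-\bar u|\lesssim R^p,\qquad|v-\bar v|\lesssim R^q,\qquad|\xi^*-\bar\eta^*-\Phi(u,\bar v)|\lesssim R^k,
\end{equation}
where bars refer to a fixed outcome. Indeed, let $|u_\circ-\bar u|\lesssim R^p$ and $|v_\circ-\bar v|\lesssim R^q$. Up to $O(R^{p+q})$, the last expression in \eqref{close} is the increment of $\xi^*-\Phi(u,v_\circ)$, and also the increment of $\eta^*+\Phi(u_\circ,v)$. In particular the boxes are symmetric in the two functions.

From \eqref{close} we read off three rules, used below without comment.
\begin{itemize}
\item A box determines every box with larger parameters.
\item A pair of boxes is equivalent to the box with the minima of their parameters.
\item $(B(p,q,k),u_{p'})\simeq B(p',q,k)$ for $p'\le p$, and similarly for $v$.
\end{itemize}
By the separation of $E$ and by \eqref{drift},
\[
\gamma\simeq B(0,0,0),\qquad T_l\simeq B(-j_l,2j_l,j_l),\quad j_l=\tfrac l{2n}.
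\]

\emph{Regularization.} Consider all tuples of at most four variables $u_p$, $v_q$, $B(p,q,k)$ with parameters in $\frac1{2n}\Z$. These are $C_n$ maps on $\Omega_0$. Pigeonhole to a subset $\Omega_1$, of proportion $\vartheta_0\ge(\log R)^{-O_n(1)}$, on which the $\Omega_0$-fibers of each map have sizes in one dyadic range. Repeatedly delete any fiber that retains less than the proportion $\vartheta_0/(2C_n)$ of its original elements. At most half of $\Omega_1$ is lost. On the remaining set $\Omega$, the fibers of each map have equal size up to a factor $R^{o(1)}$.

Give $\Omega$ the uniform measure. Let $H$ be Shannon entropy, and let $h=\lim H/\log R$. All limits are taken along a fixed nonprincipal ultrafilter. Write $I(X;Y|Z)=h(X|Z)-h(X|Y,Z)$. These quantities obey the usual entropy inequalities, respect $\simeq$, and are Lipschitz in the parameters. For the tuples $(X,Y)$ above,
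\begin{equation}\label{reg}
Y\text{ takes }R^{h(Y|X)+o(1)}\text{ values on every fiber of }X .
\end{equation}

For $0\le j\le\frac12$ and $0\le q\le1$, define the Lipschitz functions
\begin{gather*}
\tau(j)=\lim\sum_{l<2nj}\log_Rm_l,\qquad U(j)=\lim\sum_{l<2nj}\log_R\Upsilon_l,\\
V(j)=h\big(\gamma\,|\,B(-\tfrac12,2j,j)\big),\qquad L(q)=V(q/2)-U(q/2),\\
e(p,q)=-h(B(p,q))-p-L(q)\qquad(-q/2\le p\le1).
\end{gather*}
Informally, $L$ measures how often the energy of $f_1$ is reused by different values of $y$, and $e(p,q)$ measures the energy per unit length in a box. Let $g_i=\lim\log_RG_i$.

\begin{lemma}\label{prof}
The following hold.
\begin{enumerate}
\item[(i)] $h(\gamma)=\lim\log_R|E|$, and $h(u_{-j}|\gamma)=h(u_{-j}|\gamma,v)=\tau(j)$.
\item[(ii)] For $j'\le j$,
\[
U(j)-U(j')\ge\max\big\{j-j'-\tau(j)+\tau(j'),\ \tfrac12(L(2j)-L(2j'))\big\}.
\]
\item[(iii)] For $0\le q'\le q$, $\ h\big(v_{q'}|B(-\frac12,q,\frac q2)\big)\ge L(q)-L(q')$. In particular $L(q)\le q$.
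\item[(iv)] For $0\le q'\le2k\le q$,
\[
h\big(B(-\tfrac12,q',k)\,|\,B(-\tfrac12,q,\tfrac q2)\big)\ge L(q)-L(q')+U(\tfrac q2)-U(k).
\]
\item[(v)] $2g_1\le2L(1)+e(0,0)-e(p,1)$ for all $p\in[-\frac12,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Reveal $\gamma$, and then the two chains in either order. The entropy increments are at most $\log|E|$, $\log m_l$ and $\log m_l'$. By \eqref{size} the total deficit is $o(\log R)$. Given $\gamma$, the variable $u_{-j_l}$ and the tuple $(T_1,\dots,T_l)$ fix each other up to $R^{o(1)}$ choices. This proves (i).

(ii) Let $Z_l=(u,T_l)\simeq B(-\frac12,2j_l,j_l)$ and $w_l=H(Z_l|Z_{l+1})$. Then $V(j)=\lim\sum_{l<2nj}w_l/\log R$. We omit errors $O(\ve\log N)$ per step, since their sum is $o(\log R)$. By (d), $w_l\le3\log\Upsilon_l$. So the increments of $V$ are at most three times those of $U$, which is the second inequality. The first follows from (b).

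(iii) Given $(Z_{l+1},v_{2j_l})$, the node $T_l$ lies in one of $\lessapprox1$ windows. By (c), $H(v_{2j_l}|Z_{l+1})\ge w_l-\log\Upsilon_l$. For $l<l^*$, the variable $Z_{l+1}$ determines $(Z_{l^*},v_{2j_{l+1}})$. Now sum over $l$ by the chain rule.

(iv) Pass through $B(-\frac12,2k,k)$. The first step contributes $V(q/2)-V(k)$. By (iii), the second contributes at least $L(2k)-L(q')$.

(v) Let $a_0=\lim\log_RA_1$ and $\mathcal N=2\lim\log_R\beta_{n-1}+\frac12+h(T_n)$. Multiply the inequalities (a), and use $h(\gamma)+\tau(\frac12)=h(T_n)+V(\frac12)$. This gives
\[
2a_0+h(\gamma)\le L(1)+\mathcal N .
\]
All nodes of level $n$ have $y=0$. So \eqref{pars} gives $\mathcal N\le\lim\log_R\|f_1\|_2^2$, whence $g_1\le a_0+L(1)$. Summing \eqref{pars} over an interval of length $R^p$, and using $|f_1|\le1$, gives $\mathcal N\le h(B(p,1))+p$. Thus $2a_0\le e(0,0)-e(p,1)$.
\end{proof}

\section{Proof of Proposition \ref{pair}}\label{ppair}

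\subsection{An incidence inequality}

Fix a \emph{corner} $(p,q)$ and a \emph{depth} $r_0\ge0$, with $p-r_0\ge-\frac12$, $q-r_0\ge-\frac12$ and $p+q\ge r_0$. Write
\[
B=B(p,q),\qquad X_r=B(p-r,q),\qquad Y_r=B(p,q-r).
\]
Note that $h(X_r|Y_{r'})=h(u_{p-r}|Y_{r'})$ for $r\le r'$.

\begin{lemma}\label{inc}
Let $0<\sigma<1$, and let $\Theta$ be continuous with $\Theta(0)=0$. Suppose that for $0<r\le r_0$
\[
h(v_{q-r}|X_{r_0})\ge\sigma r,\qquad h(u_{p-r}|Y_{r_0})\ge\Theta(r)>0 .
\]
Then $I(X_{r_0};Y_{r_0}|B)\ge\min_{0\le r\le r_0}\{\Theta(r)+\sigma r+r_0-r\}$.
\end{lemma}

\begin{proof}
We may assume $r_0>0$.

\emph{Step 1: $\Theta(r)=tr$ with $t>0$.} Let $J(r)=I(X_r;Y_r|B)$, $\iota=\inf_{0<r\le r_0}J(r)/r$ and $d=\iota+t$. Then
\begin{equation}\label{frost}
h(X_r|B)=J(r)+h(X_r|Y_r)\ge dr\qquad(0\le r\le r_0).
\end{equation}
In particular $d\le2$. The two positivity hypotheses force $p\le\lim\log_RR_1$ and $q\le\lim\log_RR_2$. So we may round $p,q$ to grid values with $R^p\le R_1$ and $R^q\le R_2$.

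Fix a fiber of $B$, and write $u=u_p+R^pa$ and $v=v_q+R^qb$. Let $z$ be the fractional part of $R^{-p-q}(\xi^*-\Phi(u,v_q))$, and set
\[
g_{a,z}(b)=z-\int_0^a\!\!\int_0^b\Phi_{xy}(u_p+R^pa',v_q+R^qb')\,db'da' .
\]
By \eqref{Phi} these functions form a transversal family, with $C^2$ distance comparable to the distance in $(a,z)$. After division by a constant they lie in the unit ball. By \eqref{close}, $X_r$ is equivalent to the $R^{-r}$-square containing $(a,z)$. Likewise $Y_r$ is equivalent to the $R^{-r}$-square containing $(b,g_{a,z}(b))$.

Let $\varrho\sim R^{-r}$, and choose one curve for each value of $X_r$. By \eqref{reg} and \eqref{frost}, these curves form a $(\varrho,d,R^{o(1)})$-set. The values of $Y_r$ on a fiber of $X_r$ give $R^{h(Y_r|X_r)+o(1)}$ squares within $O(\varrho)$ of the chosen curve. By the first hypothesis they form a $(\varrho,\sigma,R^{o(1)})$-set. Move them vertically onto the curve and apply Theorem \ref{fur}. We obtain
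\[
J(r)=h(Y_r|B)-h(Y_r|X_r)\ge r\min\{d,\tfrac{d+\sigma}2,1\}.
\]
Thus $\iota\ge\min\{\iota+t,\frac{\iota+t+\sigma}2,1\}$, which forces $\iota\ge\min\{\sigma+t,1\}$.

\emph{Step 2: general $\Theta$.} We may take $\Theta(r)=h(u_{p-r}|Y_{r_0})$. For $1\le i\le m$ let $t_i=(1-\sigma)i/m$, and let $s_i$ minimize $\Theta(r)-t_ir$ on $[0,r_0]$. Put $s_{m+1}=r_0$. The $s_i$ are nondecreasing.

The pair $(Y_{r_0},X_{s_i})$ determines $B(p-s_i,q-r)$ for $r\le r_0-s_i$. Also $\Theta(s_i+r)-\Theta(s_i)\ge t_ir$. Step 1 at the corner $(p-s_i,q)$ therefore gives
\[
I(X_{s_{i+1}};Y_{r_0}|X_{s_i})\ge(\sigma+t_i)(s_{i+1}-s_i).
\]
For $i<m$ we have $\Theta(s_{i+1})-\Theta(s_i)\le t_{i+1}(s_{i+1}-s_i)$. Summing over $i$,
\[
I(X_{r_0};Y_{r_0}|B)\ge\Theta(s_m)-\Theta(s_1)+(\sigma-\tfrac1m)(s_m-s_1)+r_0-s_m .
\]
As $m\to\infty$ we have $\Theta(s_1)\le t_1r_0\to0$, and hence $s_1\to0$.
\end{proof}

\subsection{Choice of scale}

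Let $M(q)=\max_{-q/2\le p\le1}e(p,q)$, and let $q_1$ maximize $L(q)-q/3$ on $[0,1]$.

\begin{lemma}\label{prop}
$2g_1\le2L(q_1)+e(0,0)-M(q_1)$.
\end{lemma}

\begin{proof}
Let $0\le q'<q\le1$ and $\Delta=q-q'$. We claim that $M(q)\ge M(q')$. We also claim that if $0<\sigma<1$ and $L(q)-L(q-r)\ge\sigma r$ for $0\le r\le\Delta$, then
\begin{equation}\label{drop}
M(q)-M(q')\ge\tfrac{1+\sigma}2\Delta .
\end{equation}

Fix $p\ge-q'/2$. Put $Z=B(p,q')$, $\kappa=\min\{\Delta,2p+q'\}$ and
\[
r_0=\tfrac12(\kappa+\Delta)=\min\{\Delta,p+q/2\}.
\]
We work at the corner $(p,q)$. Let $\mathcal U=0$ if $\kappa=r_0$, and $\mathcal U=U(r_0-p)-U(\kappa-p)$ otherwise. The box $B(-\frac12,q,\frac q2)$ determines $X_{r_0}$. By Lemma \ref{prof}(iii), or by (iv) with $k=p+q'$, we get $h(Z|X_{r_0})\ge L(q)-L(q')+\mathcal U$. Hence
\begin{equation}\label{ee}
e(p,q)-e(p,q')\ge I(X_{r_0};Z|B)+\mathcal U\ge0 .
\end{equation}
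This proves the first claim.

Let $\Theta(r)=h(u_{p-r}|Z)$ and $\tilde\Theta(r)=\Theta(r)-\frac{1-\sigma}2r$. If $\kappa<r_0$, then $(\gamma,u_{p-\kappa})$ determines $Z$. So $\tau(r-p)-\tau(\kappa-p)\le\Theta(r)-\Theta(\kappa)$ for $r\in[\kappa,r_0]$. Use the first bound of Lemma \ref{prof}(ii) on $[\kappa-p,r-p]$, and the second on $[r-p,q/2]$. This gives
\begin{equation}\label{UU}
\mathcal U\ge\tfrac{1+\sigma}2(r-\kappa)-\tilde\Theta(r)+\tilde\Theta(\kappa)+\sigma(r_0-r),\qquad\kappa\le r\le r_0 .
\end{equation}
The same inequality is trivial if $\kappa=r_0$.

Let $r_1$ be the largest minimizer of $\tilde\Theta$ on $[0,r_0]$. By the definition of $M$,
\[
I(X_{r_1};Z|B)=h(X_{r_1}|B)-\Theta(r_1)\ge e(p,q)-M(q)+r_1-\Theta(r_1).
\]
Lemma \ref{inc} applies at the corner $(p-r_1,q)$, with depth $r_0-r_1$ and the function $\Theta(r_1+\cdot)-\Theta(r_1)$. Its first hypothesis is Lemma \ref{prof}(iii). So for some $r\in[r_1,r_0]$,
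\[
I(X_{r_0};Z|X_{r_1})\ge\Theta(r)-\Theta(r_1)+\sigma(r-r_1)+r_0-r .
\]
Inserting both bounds in \eqref{ee},
\[
M(q)-e(p,q')\ge\tilde\Theta(r)-2\tilde\Theta(r_1)+r_0-\tfrac{1-\sigma}2r+\mathcal U .
\]
Since $\tilde\Theta(r_1)\le0$, we have $\tilde\Theta\ge2\tilde\Theta(r_1)$ everywhere. Apply \eqref{UU} at the point $\max(r,\kappa)$. The right side is then at least $(1+\sigma)(r_0-\kappa/2)=\frac{1+\sigma}2\Delta$, which proves \eqref{drop}.

Finally let $\sigma_i=i/(3m)$ for $0\le i\le m$. Let $q^{(i)}$ maximize $L(q)-\sigma_iq$, with $q^{(m)}=q_1$. Then $\Delta_i=q^{(i)}-q^{(i+1)}\ge0$. Since $\frac{1+\sigma_i}2\ge2\sigma_i$, the two claims give
\[
M(q^{(i)})-M(q^{(i+1)})\ge2\sigma_i\Delta_i\ge2\big(L(q^{(i)})-L(q^{(i+1)})\big)-\Delta_i/m .
\]
Also $M(1)\ge M(q^{(0)})$ and $L(1)\le L(q^{(0)})$. Summing and letting $m\to\infty$ gives $2L(1)-M(1)\le2L(q_1)-M(q_1)$. Now use Lemma \ref{prof}(v).
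\end{proof}

\subsection{Interaction of the two functions}

From now on, $L_i,U_i,V_i,q_i$ refer to $f_i$, while $\tau$ and $e$ still refer to $f_1$. Let $\ell_i=L_i(q_i)$. By the choice of $q_i$,
\begin{equation}\label{third}
\ell_i-L_i(q_i-r)\ge r/3\quad(0\le r\le q_i),\qquad\text{so}\quad q_i\le3\ell_i .
\end{equation}
Put $d_1=\min\{3\ell_1,q_1+q_2/2\}$ and $d_2=\min\{3\ell_2,q_2+q_1/2\}$. By symmetry we may assume $d_1\ge d_2$. We shall prove $g_1+2g_2\le0$, which is the desired contradiction.

For $p\ge-q_1/2$ let
\[
\D(p)=e(p,q_1)-e(0,0)=h(\gamma)-h(B(p,q_1))-p-\ell_1 .
\]
Lemma \ref{prop} gives $2g_1\le2\ell_1-\max\D$. Applied to $f_2$ and the box $B(q_2,q_1)$, it gives $2g_2\le3\ell_2+q_1-q_2-\ell_1-\D(q_2)$. So it suffices to prove
\begin{equation}\label{goal}
\D(q_2)+\tfrac12\max\D\ge3\ell_2+q_1-q_2 .
\end{equation}

Let $\vartheta(p)=L_2(p)$ for $p\ge0$, and $\vartheta(p)=-\tau(-p)$ for $p\le0$. Put
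\[
\Psi(p)=2\vartheta(p)+\tfrac23(q_1-p).
\]
We use corners $(p,q_1)$, and abbreviate $X=X_{r_0}$, $Y=Y_{r_0}$ and $I=I(X;Y|B)$. Call $(p,r_0)$ \emph{admissible} if
\[
r_0\le\min\{3\ell_1,\ p+q_1/2,\ q_1+p/2\}.
\]
For an admissible pair and $0\le r\le r_0$,
\begin{equation}\label{adm}
h(v_{q_1-r}|X)\ge r/3,\qquad h(u_{p-r}|Y)\ge\vartheta(p)-\vartheta(p-r).
\end{equation}
Indeed, $B(-\frac12,q_1,\frac{q_1}2)$ determines $X$. By Lemma \ref{prof}(iii) and \eqref{third}, the first entropy is at least $\min\{r/3,\ell_1\}=r/3$. For $p\ge0$, the box $Z_p=B(p,-\frac12,\frac p2)$ determines $Y$. So Lemma \ref{prof}(iii) for $f_2$ handles the nonnegative scales in the second entropy. For the negative scales, condition further on $(\gamma,v)$ and use Lemma \ref{prof}(i).

\begin{lemma}\label{vert}
Let $-q_1/2\le p\le q_1$ and $r_0=p+q_1/2\le3\ell_1$. Suppose that $\vartheta(p-r)<\vartheta(p)$ for $0<r\le r_0$. Then $\D(p)\ge\Psi(p)$.
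\end{lemma}

\begin{proof}
The pair $(p,r_0)$ is admissible. Computing $h(\gamma,X)$ in two ways gives $\D(p)=I+\Sigma-p$, where
\[
\Sigma=h(X|Y)+h(\gamma|X)-\tau(q_1/2)-\ell_1 .
\]
By Lemma \ref{inc} and \eqref{adm}, there is $p'\in[-q_1/2,p]$ with
\[
I\ge\vartheta(p)-\vartheta(p')+\tfrac13(p-p')+p'+q_1/2 .
\]
It therefore suffices to show
\begin{equation}\label{Sig}
\Sigma\ge\vartheta(p)+\vartheta(p')-\tfrac23p'+q_1/6 .
\end{equation}

Suppose first that $p'=-j\le0$. By \eqref{adm}, $h(X|Y)\ge\vartheta(p)+\tau(q_1/2)$. Also $h(\gamma|X)\ge V_1(q_1/2)=\ell_1+U_1(q_1/2)$. By Lemma \ref{prof}(ii) and \eqref{third},
\[
U_1(q_1/2)\ge j-\tau(j)+\tfrac16(q_1-2j).
\]
These three bounds give \eqref{Sig}.

Suppose now that $p'>0$. Let $X'=B(-q_1/2,0,p'/2)$ and $\tilde u=u_{-q_1/2}$. Then $h(\gamma|X)=h(X'|X)+h(\gamma|X')$. Condition the first term further on $u$, and use Lemma \ref{prof}(iv), (ii) and \eqref{third}. In the second term, note that $(\tilde u,Z_{p'})$ determines $X'$. Thus
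\[
h(\gamma|X)\ge\ell_1+\tfrac16(q_1-p')+h(\gamma|\tilde u,Z_{p'}).
\]
Since $p'\le q_1$, the box $Z_{p'}$ determines $(u_{p'},Y)$. So by \eqref{adm},
\[
h(X|Y)\ge\vartheta(p)-\vartheta(p')+h(\tilde u|Z_{p'}).
\]
The final terms of these two inequalities add up to
\[
h(\gamma,\tilde u|Z_{p'})=V_2(p'/2)+\tau(q_1/2).
\]
By Lemma \ref{prof}(ii) and (iii), $V_2(p'/2)\ge\frac32L_2(p')\ge2\vartheta(p')-p'/2$. Again \eqref{Sig} follows.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Let $j_*$ be the largest $j\le q_1/2$ with $\tau(j)=0$. Lemma \ref{vert} gives
\begin{equation}\label{fine}
\D(-j_*)\ge\Psi(-j_*)=\tfrac23(q_1+j_*).
\end{equation}
Since $d_2\le d_1$, the pair $(q_2,r_0)$ is admissible whenever $r_0\le d_2$.

\emph{Case 1: $3\ell_2\le q_2+j_*$.} Take $r_0=3\ell_2=d_2$. By \eqref{third} and \eqref{adm}, Lemma \ref{inc} applies with $\Theta(r)=r/3$. So $I\ge\frac23r_0$, and $h(X|B)=I+h(X|Y)\ge r_0$. The box $B(-j_*,q_1)$ determines $X$. Hence
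\[
\D(q_2)\ge\D(-j_*)+3\ell_2-q_2-j_* .
\]
Adding $\frac12\D(-j_*)$ and using \eqref{fine} gives \eqref{goal}.

\emph{Case 2: $3\ell_2>q_2+j_*$.} Let $p^*$ maximize $\Psi$ on $[-j_*,q_2]$, and take $r_0=q_2-p^*\le d_2$. The function $\Theta(r)=\vartheta(q_2)-\vartheta(q_2-r)$ is at least $r/3$ on $[0,r_0]$. By the choice of $p^*$, the minimum in Lemma \ref{inc} is attained at $r_0$. Thus
\[
\D(q_2)-\D(p^*)=I+h(X|Y)-r_0\ge2\Theta(r_0)-\tfrac23r_0=\Psi(q_2)-\Psi(p^*).
\]
The right side of \eqref{goal} is $\frac32\Psi(q_2)$. So it remains to show that $\D(p^*)\ge\Psi(p^*)$.

Since $\vartheta=0$ on $[-j_*,0]$, either $p^*=-j_*$ or $p^*>0$. The first possibility is covered by \eqref{fine}. In the second, $\vartheta(p)<\vartheta(p^*)$ for all $p<p^*$, and $p^*\le\frac32L_2(p^*)\le\frac32\ell_2$. To apply Lemma \ref{vert} we need
\[
p^*\le q_1,\qquad p^*+q_1/2\le3\ell_1 .
\]
If $d_2=q_2+q_1/2$, both follow from $d_2\le d_1$ and $p^*\le q_2$.

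If $d_2=3\ell_2$, then $\ell_2\le\ell_1$, and the second follows from \eqref{third}. Moreover $q_2\le3\ell_2\le q_1+q_2/2$. Hence $q_2\le2q_1$ and $3\ell_2\le2q_1$, which gives the first.
\end{proof}

This completes the proofs of Proposition \ref{pair} and Theorem \ref{local}.

\section{Proof of Theorem \ref{main}}\label{pmain}

\subsection{Decomposition}

Permuting $x_1,x_2,x_3$, or changing all their signs, preserves $D$ up to sign. By a conic partition of unity we may work in the sector $x>0$, $-\frac23x\le y\le2x$. There $|x_1|\sim|x_3|\sim|x|+|y|$.

By the Weierstrass preparation theorem and Puiseux's theorem,
\[
P=P_0(x,y)\,x^k\prod_{i=1}^m(y-r_i(x)),\qquad P_0(0)\ne0,
\]
where the $r_i$ are convergent Puiseux series vanishing at $0$. Let $\psi_0=0$ and $\psi_i=\operatorname{Re}r_i$. Real and imaginary parts are taken coefficientwise.

A nonzero Puiseux series $g$ of order $b>0$ satisfies $|g(z)|\sim|z|^b$ and $|g'(z)|\sim|z|^{b-1}$ for small $z$ in a sector around the positive axis. Choose $\mathcal V$ so small that this applies to the nonzero series among $\psi_i-\psi_j$, $\operatorname{Im}r_i$ and $x+\psi_i$.

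Using smooth dyadic partitions, split the sector, up to a null set, into \emph{pieces}
\[
x\sim\sigma,\qquad|y-\psi_i(x)|\sim w_i\quad(0\le i\le m).
\]
For a nonempty piece, let $w=\min w_i$, and let $\psi$ be a corresponding $\psi_i$. Put
\[
\nu=w_0/w,\qquad\ell=\sigma/\nu\gtrsim w,\qquad\mu=\sigma^k\prod_{i=1}^m\big(w_i+|\operatorname{Im}r_i(\sigma)|\big).
\]
Since $w_i\sim w+|\psi_i-\psi|(\sigma)$, there are $O(1)$ pieces for each pair $(\sigma,w)$.

We have $|\psi_i'|\lesssim(w_0+w_i)/\sigma\lesssim w_i/\ell$. So on a complex polydisc of radii $c\ell$ and $cw$ about a point of the piece, $y-\psi_i(x)$ varies by $O(cw_i)$. For small $c$ it follows that $|P|\sim\mu$ there. By Cauchy's estimates, the hypotheses of Theorem \ref{local} hold on rectangles that meet the piece and whose sides are suitable small multiples of $\ell$ and $w$. The cut-off of the piece is smooth at the same scale, and can be removed by a Fourier series.

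The piece meets $O(\nu)$ rectangles of such a grid, and their projections to each $x_j$ have bounded overlap. This is clear if $\nu\lesssim1$. If $\nu$ is large, the piece lies within $O(w)$ of the graph of $\psi$, and $|\psi|\sim w_0$, $x+\psi\sim\sigma$. So $|\psi'|\sim w/\ell$ and $|1+\psi'|\sim1$, which gives the claim.

To each piece attach the quantity
\[
K_\delta=\max_{\ell'\in\{\ell,w\}}(\mu\ell'w^2)^{-\delta}\,\ell'^{\,1-\alpha_1-\alpha_3}w^{1-\alpha_2}.
\]
By \eqref{range} there is $c>0$ such that
\begin{equation}\label{K0}
\nu^{(1-\alpha)_+}K_0\lesssim w^c .
\end{equation}
Indeed, the left side is $O(w^{2-\alpha})$ if $\alpha_1+\alpha_3\ge1$, and $O(w^{1-\alpha_2})$ otherwise.

\begin{lemma}\label{rect}
Let $\mathcal V'$ be any neighborhood of $0$. For each piece and each $\nu'\in\{1,\nu\}$, there are $\sim\nu'$ rectangles $Q\subset\mathcal V'$ with horizontal side $\sim\ell$ and shorter vertical side $\sim w$, such that:
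\begin{itemize}
\item their projections to each $x_j$ are disjoint;
\item $|P|\lesssim\mu$ on $5Q$;
\item $|x_1|\sim|x_3|\sim\nu'\ell$ and $|x_2|\sim\nu'w$ on $Q$.
\end{itemize}
The constants may depend on $\mathcal V'$, but not on the piece.
\end{lemma}

\begin{proof}
Let $(i,j)$ be a vertex of the Newton polygon of $P$. For $\mathcal V$ small, $|\partial_x^i\partial_y^jP|\gtrsim1$ on $\mathcal V$. Cauchy's estimates then give $\ell^iw^j\lesssim\mu$. Also $|P|\lesssim\sum|x|^i|y|^j$, the sum being over the vertices. So $|P|\lesssim\mu$ for $|x|\lesssim\ell$ and $|y|\lesssim w$. If $\nu'\lesssim1$, take one rectangle $[c\ell,2c\ell]\times[c'w,2c'w]$.

If $\nu'=\nu$ is large, center small rectangles at points of the graph of $\psi$ over $x\sim c\sigma$, spaced $\sim\ell$ apart. On them $|y-r_i|\lesssim w+|\psi-\psi_i|(\sigma)+|\operatorname{Im}r_i(\sigma)|$, so $|P|\lesssim\mu$.
\end{proof}

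Let $\rho=1/(1-3\delta)$. On the rectangles of Lemma \ref{rect},
\[
W_\delta\gtrsim\mu^{-\delta}(\nu'\ell)^{2\delta-\alpha_1-\alpha_3}(\nu'w)^{\delta-\alpha_2}(\ell/w)^{\theta_2},
\]
and their total area is $\sim\nu'\ell w$. On the piece itself the reverse bound holds with $\nu'=\nu$, and the area is $O(\nu\ell w)$. Therefore
\begin{equation}\label{WK}
\nu^{(1-\alpha)_+}K_\delta\lesssim\|W_\delta\|_{L^\rho(\mathcal V')},\qquad
\|W_\delta\|_{L^\rho(\text{piece})}\lesssim\nu^{1-\alpha}K_\delta .
\end{equation}

\subsection{The upper bound}

Suppose that $W_\delta\in L^\rho(\mathcal V')$. Integrability near the line $x_j=0$ gives $\alpha_j-\delta<1-3\delta$. Integrability near the origin gives $\alpha-3\delta<2(1-3\delta)$. So the numbers $\beta_j=(\alpha_j-\delta)_+/(1-3\delta)$ lie in $[0,1]$ and have sum at most $2$.

Let $Q$ be a grid rectangle of a piece. Cut it into squares of side $\sim w$. The inequalities of Young and H\"older give
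\[
\iint_Q\prod_j|f_j(x_j)|\lesssim\max_{\ell'\in\{\ell,w\}}\ell'^{\,1-\beta_1-\beta_3}w^{1-\beta_2}\prod_j\|f_j\|_{1/\beta_j}.
\]
Interpolate this with Theorem \ref{local} for $\phi=\lambda S$, giving the latter the weight $3\delta$. The form on $Q$ then has norm $\lesssim|\lambda|^{-\delta+\epsilon}K_\delta$, with each $\alpha_j$ replaced by $\max(\alpha_j,\delta)$ both in the norm and in $K_\delta$.

H\"older's inequality on the projections of $Q$ restores the exponents $\alpha_j$. Here we use that if $\alpha_1<\delta$ or $\alpha_3<\delta$, then $\beta_1+\beta_3\le1$, so the maximum is comparable to its value at $\ell'=\ell$.

Sum over the $O(\nu)$ rectangles, using the bounded overlap. By \eqref{WK}, the form on the piece has norm
\[
\lesssim|\lambda|^{-\delta+\epsilon}\nu^{(1-\alpha)_+}K_\delta\lesssim|\lambda|^{-\delta+\epsilon}.
\]
The same argument with $\delta=0$ does not use Theorem \ref{local}, and bounds this norm by $O(w^c)$, in view of \eqref{K0}.

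Use the first bound for the $O(\log^2(2|\lambda|))$ pieces with $w\ge|\lambda|^{-1/c}$, and the second for the others. The total is $O(|\lambda|^{-\delta+2\epsilon})$. Letting $\delta$ approach $\delta_S(\mathbf p)$ proves the upper bound.

\subsection{Sharpness}

Let $a(0)\ne0$, and suppose that $\Lambda_S$ has norm $O(|\lambda|^{-\delta})$ for some $\delta>0$. Choose $\mathcal V'$ on which $a$ is close to $a(0)$.

Take $M$ rectangles $Q_i\subset\mathcal V'$ of size $\ell'\times w$, $w\le\ell'$, with disjoint projections and with $|P|\lesssim\mu$ on $5Q_i$. Let $\lambda=c(\mu\ell'w^2)^{-1}$ with $c$ small. By Lemma \ref{normal}, on $Q_i$ the phase $\lambda S$ is within $1/10$ of a sum $\sum_j\phi_{i,j}(x_j)$.

Let $f_j=\pm e^{-i\phi_{i,j}}$ on the $x_j$-projection of $Q_i$, and zero elsewhere. For $j=1,2,3$ use the signs $\epsilon_i$, $\epsilon_i'$ and $\epsilon_i\epsilon_i'$, where the $\epsilon_i$ and $\epsilon_i'$ are independent random signs. Cross terms have mean zero, so $|\mathbb E\Lambda_S|\gtrsim M\ell'w$. Hence
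\begin{equation}\label{test}
M^{1-\alpha}\ell'^{\,1-\alpha_1-\alpha_3}w^{1-\alpha_2}\lesssim(\mu\ell'w^2)^\delta .
\end{equation}

First take $M\sim1/w$ squares along the line $y=x$, with $\mu=1$. Letting $w\to0$ shows that $\delta\le1/3$.

Next take the rectangles of Lemma \ref{rect} with $\nu'=\nu$, or one square inside each of them. Then \eqref{test} gives $\nu^{1-\alpha}K_\delta\lesssim1$ for every piece.

Let $0\le\delta'<\delta$. We have $K_{\delta'}\le K_0^{1-\delta'/\delta}K_\delta^{\delta'/\delta}$. So \eqref{K0} gives $\nu^{1-\alpha}K_{\delta'}\lesssim w^{c'}$ for some $c'>0$. For each $w$ there are $O(\log(2/w))$ pieces. Summing the second inequality of \eqref{WK} shows that $W_{\delta'}\in L^{1/(1-3\delta')}$ near $0$. Therefore $\delta\le\delta_S(\mathbf p)$. \qed

\end{document}
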